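# Cheeger's finiteness theorem with only integral curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that noncollapsed closed $n$-manifolds with bounded volume and bounded $\int|\mathrm{Rm}|^{n/2}$ have finitely many diffeomorphism types. No further curvature bound and no Sobolev inequality is assumed. In dimension four, a bound on $\int|\mathrm{Ric}|^2$ suffices. The estimate behind these results is linear in the curvature integral.

## 1. Results

Debin [De] proved a compactness theorem for surfaces in which control of the curvature integral replaces the pointwise bound of Cheeger–Gromov theory. In dimension $n$, the corresponding scale-invariant integral is $\int|\mathrm{Rm}|^{n/2}$. We show that it controls the smooth topology of noncollapsed manifolds.

Unless stated otherwise, manifolds are smooth, closed, connected and of dimension $n\ge3$. Call $(M,g)$ *$v$-noncollapsed* if $\operatorname{vol}B(x,r)\ge vr^n$ for all $x$ and all $r\le1$.

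**Theorem A.** *Every $v$-noncollapsed $(M^n,g)$ carries a metric $h$ with*
$$|\sec_h|\le1,\qquad \operatorname{inj}_h\ge1,\qquad \operatorname{vol}(h)\le C(n,v)\Big(\operatorname{vol}(g)+\int_M|\mathrm{Rm}_g|^{n/2}\Big).$$
*If $n=4$, the integral can be replaced by $\int_M|\mathrm{Ric}_g|^2$. In either case, by Cheeger's theorem [Ch], a bound on the right-hand side allows only finitely many diffeomorphism types.*

The proof requires a theory of Ricci limits at the critical exponent. Call $B(o,R)$ *$\varepsilon$-small* if $\|\mathrm{Ric}_-\|_{L^{n/2}(B(o,R))}\le\varepsilon$ and $\operatorname{vol}B(x,r)\ge vr^n$ for all $x\in B(o,R)$ and $r\le R$. Call a sequence $(M_i,g_i,o_i)$ *admissible* if $B(o_i,R_i)$ is $\varepsilon_i$-small, where $R_i\to\infty$ and $\varepsilon_i\to0$.

**Theorem B.** *Every admissible sequence, with its Riemannian volumes, subconverges in the pointed measured Gromov–Hausdorff sense to an $\mathrm{RCD}(0,n)$ space $(X,d,\mathcal H^n)$.*

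**Corollary C.** *A sequence of $v$-noncollapsed manifolds for which the right-hand side in Theorem A is bounded has a Gromov–Hausdorff convergent subsequence. The limit is a topological manifold away from finitely many points.*

In dimension four, let $Y[g]$ be the Yamabe constant and put $\sigma_2=\frac1{24}R^2-\frac12|\mathring{\mathrm{Ric}}|^2$. The integral $\int\sigma_2$ is conformally invariant and equals $16\pi^2$ on $S^4$.

**Corollary D.** *(a) Given $y,\Lambda>0$, only finitely many smooth closed 4-manifolds admit a metric with $Y[g]\ge y$ and $\int\sigma_2\ge-\Lambda$. The same holds for the conditions $Y[g]>0$ and $\int\sigma_2\ge y$.*

*(b) There is $\varepsilon>0$ such that a closed 4-manifold with $Y[g]>0$ and $\int\sigma_2\ge16\pi^2-\varepsilon$ is diffeomorphic to $S^4$.*

### Previous results

- Anderson–Cheeger [AC] proved finiteness assuming bounds on both $\int|\mathrm{Rm}|^{n/2}$ and $|\mathrm{Ric}|$. Qian [Q] weakened the latter to an $L^p$ bound with $p>n/2$, and Jiang–Wei [JW] weakened it to a lower bound. Lee–Lee [LL] asked whether the Ricci assumption can be removed. Theorem A removes it.
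- For $n=4$, Cheeger–Naber [CN] proved finiteness assuming $|\mathrm{Ric}|\le3$. Their argument extends to $L^p$ bounds with $p>2$; see [JW]. Jiang–Wei asked whether an $L^2$ Ricci bound suffices when also $\mathrm{Ric}\ge-3$. Theorem A shows that it does, even without the lower bound.
- Counterparts of Theorem B were known for $p>n/2$ [PW] and under Kato conditions [CMT]. A small $L^{n/2}$ norm gives no Kato bound.
- The $\mathrm{Rm}$ case of Corollary C was proved in [LL] under additional Sobolev and upper volume-ratio bounds.
- Chang–Qing–Yang [CQY1] proved Corollary D(b) and the second part of D(a) for Bach-flat metrics with bounded Weyl energy. The general statement D(b) is raised as a question in [CQY2].

The linear bound is optimal, as connected sums of many copies of $S^1\times S^{n-1}$ show. Attaching tiny copies of a fixed handle to a flat torus shows that the exponent $n/2$ cannot be lowered. The manifolds $S^3/\mathbb Z_k\times T^{n-3}$ show that noncollapsing cannot be dropped.

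### Method

Section 3 uses the conformal change of Carron–Mondello–Tewodrose [CMT]. Our conformal factor is unbounded, but its integrals along geodesics are controlled, as in the surface theory used in [De]. Sections 4 and 5 adapt Anderson's blow-up method [An] and Cheeger–Naber's transformation and slicing method [CN]. At the critical exponent, volume ratios are not almost monotone over long ranges of scales. We compensate by using the discreteness of the densities of flat cones. In Section 6 this gives a single flux estimate that replaces the usual bubble tree.

## 2. Conventions and quoted facts

Constants $C,c>0$ depend on $n,v$ unless indicated, and $\Psi(\sigma)$ denotes a quantity tending to zero with $\sigma$. We write $|A|$ for volume, $[f]_B$ for an average, and
$$\nu(x,r)=|B(x,r)|/(\omega_nr^n).$$
We pass to subsequences freely and often omit the index $i$.

In an admissible sequence, $R_i$ may be taken to diverge as slowly as we wish. Blow-ups at points of $B(o_i,R_i/2)$ are admissible. Tangent cones of limits are again limits of admissible sequences, by a diagonal argument. A statement about all admissible sequences gives, by contradiction, a uniform statement about $B(y,s)$ whenever $B(y,s/\varepsilon)$ is $\varepsilon$-small.

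We use two selection procedures for a function $e$ with positive infimum on a subset $W\subset M$.

*Point picking.* Given $y_0\in W$ and $A>0$, there is $y\in W$ with $d(y,y_0)\le2Ae(y_0)$, $e(y)\le e(y_0)$, and $e\ge e(y)/2$ on $W\cap B(y,Ae(y))$. To find it, move repeatedly to a point violating the last condition.

*Greedy selection.* There are finitely many disjoint balls $B(x_j,e(x_j))$, with $x_j\in W$, such that $\min_j(d(\cdot,x_j)+e(x_j))\le5e$ on $W$. At each stage, choose an available ball whose radius is at most twice the infimum of the available radii.

We quote the following standard facts.

**(R1)** Consider complete pointed weighted manifolds with $\mathrm{Ric}_{N_i}\ge-\kappa_i$, where $N_i\to n$ and $\kappa_i\to0$. If the unit balls at the base points have measure bounded above and below, a subsequence converges to an $\mathrm{RCD}(0,n)$ space [GMS]. On bounded balls there are uniform Poincaré inequalities, uniform gradient estimates for harmonic functions, and cutoffs with uniformly bounded gradient and Laplacian [Ji, MN].

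**(R2)** Along such a sequence, bounded harmonic functions on balls subconverge, locally uniformly and strongly in $H^{1,2}_{\rm loc}$, to harmonic functions. Every harmonic function on the limit arises in this way on each bounded ball [AH].

**(R3)** On an $\mathrm{RCD}(0,n)$ space, nonnegative or sublinear harmonic functions are constant. A line splits off isometrically. A harmonic map to $\mathbb R^k$ with orthonormal gradients is the projection of an isometric splitting [Gi, ABS].

**(R4)** If an $\mathrm{RCD}(0,n)$ space is locally Ahlfors $n$-regular, its tangent cone is $\mathbb R^n$ almost everywhere. Its measure is $\Theta\mathcal H^n$, where $\Theta(x)=\nu(x,0^+)$ is the density. If the measure is $\mathcal H^n$, then $\nu(x,\cdot)\le1$ is nonincreasing. If this function is constant, the space is a cone with vertex $x$ and connected cross-section, and it is $\mathbb R^n$ when the constant is $1$ [MN, DG].

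Fix a large $P=P(n)$. Call $B=B(y,s)$ *tame* if $\nu(y,s)\le3/2$ and
$$\int_B|w-[w]_B|^2\le Ps^2\int_{2B}|\nabla w|^2\quad\text{for all }w.$$
Where all balls below a given scale are tame and noncollapsed, the following hold with uniform constants on balls a fixed factor smaller [SC, HK]:

- the Euclidean Sobolev inequality;
- the bound $K(y,z)\le Cd(y,z)^{2-n}$ for Dirichlet Green functions;
- the mean-value inequality for subharmonic functions and the Hölder estimate for harmonic functions;
- the maximal and Hardy–Littlewood–Sobolev inequalities.

## 3. Proof of Theorem B

We also prove:

**(T)** *In an admissible sequence, for each $L$ and all large $i$, every ball of radius at most $L$ centred in $B(o_i,L)$ is tame.*

In Steps 1–5 we assume that all balls of radius at most $1/5$ centred in $B(o,R)$ are tame. Step 6 removes this assumption.

**Step 1: the conformal factor.** Take $\varepsilon>0$ and put $\lambda=\varepsilon^{-1/2}$. Since $|B(o,R)|\le e^{CR}$, we may lower $R$ so that $R^2\le\lambda$ and $\varepsilon^{1/2}|B(o,R)|\to0$. Choose a smooth $V\ge0$ supported in $B(o,3R/4)$, with $V\ge\mathrm{Ric}_-$ on $B(o,R/2)$ and $\|V\|_{n/2}\le2\varepsilon$.

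Summing local Sobolev inequalities gives $\int\lambda Vw^2\le o(1)\|w\|_{H^1(M)}^2$. Hence
$$(-\Delta+1)\psi=\lambda V(1+\psi)$$
has a smooth solution $\psi\ge0$ on $M$. Testing with $\psi^{2a-1}$, for fixed $a\ge1$, gives
$$c_a\|\psi^a\|_{H^1}^2\le\int\lambda V(2\psi^{2a}+1).$$
The first term on the right is absorbed, and $\int\lambda V\to0$. Thus $\psi\to0$ in $L^q$ for every $2\le q<\infty$. Put
$$f=\lambda^{-1}\log(1+\psi),\qquad \bar g=e^{2f}g,\qquad \bar m=e^{2f}\operatorname{vol}.$$
Then $f\ge0$, and $e^f\to1$ in every $L^q_{\rm loc}$.

**Step 2: distances.** Let $B$ be a ball of small fixed radius, at bounded distance from $o$, with Green function $K$. The function $\psi-\int K\lambda V(1+\psi)$ is subharmonic and at most $\psi$. So it is at most $o(1)$ on $\frac12B$.

Let $\gamma\subset\frac12B$ be a minimizing geodesic. Then
$$k(z):=\int_\gamma d(\cdot,z)^{2-n}\le C\,d(z,\gamma)^{3-n-1/n}.$$
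The $s$-neighbourhood of $\gamma$ has volume at most $Cs^{n-1}$. Since $(n-3+\frac1n)\frac n{n-2}<n-1$, the function $k$ is bounded in $L^p(B)$ for some $p>\frac n{n-2}$. Hölder's inequality gives, for some finite $q$,
$$\int_\gamma\psi\le o(1)+C\|\lambda V\|_{n/2}\|1+\psi\|_{L^q(B)}\|k\|_{L^p(B)}=o(1).$$
As $e^f\le1+\psi$, subdividing geodesics yields
$$d\le\bar d\le d+o(1)\quad\text{uniformly on bounded balls.}\tag{1}$$

**Step 3: curvature.** For smooth $F$ and $N>n$, the weighted manifold $(e^{2F}g,e^{2F}\operatorname{vol})$ has Laplacian $e^{-2F}\Delta$ and satisfies [CMT, §2.3]
$$\mathrm{Ric}_N\ge e^{-2F}\big(-\mathrm{Ric}_--\Delta F-c_N|\nabla F|^2\big),\qquad c_N=\frac{(n-2)(N-2)}{N-n}.\tag{2}$$
Choose $N$ with $c_N=R$, so that $N\to n$. We have $-\Delta f\ge V-\lambda^{-1}+\lambda|\nabla f|^2$. Thus $(\bar g,\bar m)$ has $\mathrm{Ric}_N\ge-1/\lambda$ on $B(o,R/2)$.

We make this region complete. By Laplacian comparison, there is a radial cutoff for $\bar d(o,\cdot)$, equal to $1$ up to radius $R/8$ and to $0$ beyond $R/4$, with
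$$|\bar\nabla w|\le C/R,\qquad \bar\Delta w\ge-C/R^2.$$
Smooth it by running the weighted heat flow on $M$ for a very short time. Then compose with a fixed smooth nondecreasing function that is $0$ below $1/3$ and $1$ above $2/3$. The stated properties persist.

Apply (2) to $F=f-\log w$ on the component of $\{w>0\}$ containing $o$. The resulting weighted manifold is complete. Since $2c_N\le\lambda$, it has
$$\mathrm{Ric}_N\ge-\lambda^{-1}+w\bar\Delta w-(1+2R)|\bar\nabla w|^2\ge-C/R.$$
By (R1), Step 1 and (1), the original sequence converges to an $\mathrm{RCD}(0,n)$ space $(X,d,m)$.

**Step 4: harmonic maps.** The conformal change preserves harmonic functions. Thus a harmonic $w$ on $2B$, where $B=B(o,1)$, satisfies $|\nabla w|\le Ce^f[|w|]_{2B}$ on $B$. For each finite $q$ and large $i$,
$$[|\nabla w|^q]_B^{1/q}\le C[|w|]_{2B}.\tag{3}$$
Also, (R2) holds for the original sequence. For convergent harmonic maps $u$ to $\mathbb R^k$, the Gram matrices $G=(\langle\nabla u^a,\nabla u^b\rangle)$ converge strongly in every $L^q_{\rm loc}$.

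Suppose that $G\to I$. Let $\chi$ be a cutoff from (R1), so that $|\nabla\chi|^2+|\Delta\chi|\le Ce^{2f}$. With $W=1+|\nabla u|^2$, Bochner's formula gives, for each $a\ge0$,
$$\int\chi W^a|\nabla^2u|^2\le\int|\Delta\chi|\,|W^{a+1}-(1+k)^{a+1}|+\int\chi\,\mathrm{Ric}_-W^{a+1}\longrightarrow0.\tag{4}$$
For a test function $\varphi$ on $\mathbb R^k$,
$$\int\chi\det G\,(\partial_a\varphi)(u)=-\int\varphi(u)\operatorname{div}\Big(\chi\sum_b\operatorname{cof}(G)_{ab}\nabla u^b\Big).$$
By (4), the divergence is bounded in $L^1$. Compactness in $BV$ therefore shows that
$$u_*(\chi\det G\operatorname{vol})\ \text{subconverges in }L^1(\mathbb R^k).\tag{5}$$

**Step 5: volume.** By (R4), $m=\Theta\mathcal H^n$ with $0<\Theta\le3/2$. Blowing up at almost any point reduces us to the limit $(\mathbb R^n,\Theta\mathcal L^n)$, with $\Theta$ constant.

Approximate the identity by harmonic maps $u$. By the area formula, $u_*(\chi\sqrt{\det G}\operatorname{vol})$ has integer-valued density near the origin. It differs from the measure in (5) by $o(1)$ in total variation, so this density tends to $\Theta$ in $L^1$. Hence $\Theta$ is an integer, and $\Theta=1$.

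In particular, $\limsup\nu(o,1)\le1$. The conformal change preserves Dirichlet integrals, and $\operatorname{vol}\le\bar m$. By (1), the $\bar g$-ball of radius $2$ lies between $B(o,1)$ and $B(o,2)$. Its Poincaré inequality shows that $B(o,1)$ is tame for large $i$, provided $P(n)$ is large.

**Step 6: removing the assumption.** Let $e(y)$ be the supremum of the $t$ such that $B(y,s)$ is tame for all $s\le t$. It has positive infimum on each $M_i$. If (T) fails, apply point picking with $A_i\to\infty$ slowly. At the selected point $y$, rescale a non-tame ball of radius between $e(y)$ and $2e(y)$ to radius $1$. Steps 1–5 apply to the rescaled sequence and show that this ball is tame, a contradiction.

This proves (T). Consequently Steps 1–5 apply to every admissible sequence. ∎

## 4. Harmonic coordinates

Let $u$ be a harmonic map to $\mathbb R^k$ such that no nontrivial combination of its components is constant. By unique continuation, $G_B=[G]_B$ is positive definite. Let $T_B$ be the lower triangular matrix with positive diagonal such that $T_BG_BT_B^t=I$. Put
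$$\operatorname{osc}B=\big[|T_BGT_B^t-I|\big]_B,\qquad J_\ell=|du^1\wedge\dots\wedge du^\ell|.$$
The oscillation is invariant under invertible linear changes of $u$. For $B'\subset B$,
$$|T_BG_{B'}T_B^t-I|\le\frac{|B|}{|B'|}\operatorname{osc}B.\tag{6}$$

**Lemma 1.** *There is $\tau_0>0$ with the following property. Let an admissible sequence converge to $X$. Let $u:B(o,R)\to\mathbb R^k$ be harmonic, with $u(o)=0$, $G_{B(o,1)}=I$ and $\operatorname{osc}B(o,r)\le\tau_0$ for $1\le r\le R$. Assume either*

*(a) $X=\mathbb R^n$, or*

*(b) $|\Delta J_\ell|(B(o,r))\to0$ for every $r$ and every $\ell\le k$.*

*Then $u$ subconverges to the projection of a splitting $X=\mathbb R^k\times Y$. In particular, $\operatorname{osc}B(o,1)\to0$.*

*Proof.* For small $\tau_0$, (6) gives $|G_{B(o,r)}|\le Cr^{1/2}$ for fixed $r\ge1$ and large $i$. The limit map is harmonic and satisfies $|\nabla u|\le C(1+d(o,\cdot))^{1/4}$. By (R3), it suffices to prove $G\equiv I$. In case (a) the limit is linear, so this holds.

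In case (b), adding the Green potential of $\Delta J_\ell$ makes $J_\ell$ harmonic and changes it by $o(1)$ in $L^1(B(o,r))$. The limit $J_\ell$ is therefore harmonic and nonnegative, hence constant. So $|\nabla u^1|=1$, and $u^1$ splits $X$.

Difference quotients of $u^j$ in this direction are harmonic and sublinear, hence constant. The normalization gives $\langle\nabla u^1,\nabla u^j\rangle=0$ for $j>1$. Now $|\nabla u^2|=J_2$ is constant, and we continue inductively. ∎

For a small $\delta>0$, define
$$\mathfrak r(y)=\sup\{t:\nu(y,s)\ge1-\delta\text{ for all }s\le t\}.$$
It has positive infimum on $M$, and $\nu(y,\mathfrak r(y))=1-\delta$.

**Proposition 2.** *The following holds for every sufficiently small $\delta$. Let the $M_i$ be $v$-noncollapsed, with $\mathfrak r\ge1$ on $B(o_i,1)$. Suppose that $\|\mathrm{Ric}-\lambda g\|_{L^{n/2}(B(o_i,1))}\to0$ for a constant $\lambda\ge0$.*

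*Then balls of some fixed radius about $o_i$ subconverge to a smooth Riemannian ball with $\mathrm{Ric}=\lambda g$. There are uniformly convergent charts in which $g_i$, $g_i^{-1}$, $\sqrt{\det g_i}$ and $\sqrt{\det g_i}\,g_i^{-1}$ converge in $L^4$. The limit is flat if $\|\mathrm{Rm}\|_{L^{n/2}(B(o_i,1))}\to0$.*

*Proof.* We choose a small $\tau\le\tau_0$, and then $\delta\ll\tau$. After a fixed rescaling, $B(o,1/\delta)$ is $\delta$-small and $\mathfrak r\ge1/\delta$ on it. By (T), we may also arrange
$$\|\mathrm{Ric}\|_{L^{n/2}(B(y,s))}\le\tau s^2+o(1)\qquad(y\in B(o,4),\ s\le4).$$

**Step 1: charts.** There is a harmonic $u:B(o,3/\tau)\to\mathbb R^n$ with $u(o)=0$, $G_{B(o,1)}=I$ and
$$\operatorname{osc}B(y,s)\le\tau\qquad(y\in B(o,1/\tau),\ s\le1/\tau).\tag{7}$$
Otherwise take counterexamples with $\delta\to0$. They and all their blow-ups converge to $\mathbb R^n$, by (R4). Approximate the identity by harmonic maps. At a point where (7) fails, take the largest radius with oscillation $\tau$. This radius tends to zero, and rescaling contradicts Lemma 1(a).

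Compactness and (R3) also give the following fact.

(∗) If $B(y,s/\tau')$ is $\tau'$-small and $\operatorname{osc}B(y,r)\le\tau'$ for $s\le r\le s/\tau'$, then $T_{B(y,s)}u$ distorts distances on $B(y,2s)$ by at most $\Psi(\tau')s$.

Taking $s=d(y,z)$ shows that $u$ is injective on $B(o,1)$. By (6), $G_{B(y,s)}\ge cs^{1/2}I$ for $y\in B(o,10)$ and $s\le1$. If $G(y)$ were singular, the least eigenvalue of $G_{B(y,s)}$ would be $O(s^2)$. So $G$ is nonsingular there. By (∗) and invariance of domain, $u$ is a chart on $B(o,1)$ whose image contains $U=\{|x|<1/2\}$.

**Step 2: integrability of $G^{\pm1}$.** On positive definite matrices use the distance $D(A,A')=\|\log(A^{-1/2}A'A^{-1/2})\|_{\rm op}$. For $B\subset B(o,10)$, put $\ell_B=D(G,G_B)$ and $\varphi=|T_BGT_B^t-I|$.

We have $[\varphi]_{2B}\le C\tau$. At each $y\in B$ with $\ell_B(y)>1$, stop at the largest radius at which the average of $\varphi$ is $1/2$. Vitali's lemma then covers $\{\ell_B>1\}\cap B$ by balls $B'$ of at most half the radius of $B$, with $D(G_{B'},G_B)\le1$ and total volume at most $C\tau|B|$. Iterating gives $|\{\ell_B>j\}\cap B|\le(C\tau)^j|B|$. Hence, for any prescribed $q=q(n)$ and small $\tau$,
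$$[e^{q\ell_B}]_B\le C.\tag{8}$$

**Step 3: the critical estimate.** Put $\gamma=|G^{-1/2}(\nabla G)G^{-1/2}|$ and $a(B)=\|\gamma\|_{L^n(B)}$. Both are invariant under linear changes of $u$, and $a$ is scale invariant. We claim that, for $B\subset B(o,4)$ and $\theta\le1/4$,
$$a(\theta B)\le C\theta^{1/2}\operatorname{osc}B+Ca(B)^2+C\|\mathrm{Ric}\|_{L^{n/2}(B)}.\tag{9}$$

Where $G=I$, the formula for the Christoffel symbols gives $|\nabla^2u|\le C\gamma$. Bochner's formula therefore gives, at every point,
$$|G^{-1/2}(\Delta G)G^{-1/2}|\le Cb,\qquad b=\gamma^2+|\mathrm{Ric}|.$$
Normalize $B$ to have radius $1$ and $G_B=I$, and extend $b$ by zero outside $B$. The matrix $H=G+\int K\Delta G$ is harmonic, and
$$\gamma(y)\le e^{\ell_B(y)}|\nabla H(y)|+C\int_B|\nabla_yK(y,z)|\,e^{D(G(y),G(z))}b(z)\,dz.$$
By (8), $[|H-I|]_B\le\operatorname{osc}B+C\|b\|_{n/2}$. By (3) and (8), a constant multiple of this bounds the first term in $L^{2n}(\frac14B)$. Its norm in $L^n(\theta B)$ gains a factor $\theta^{1/2}$.

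Pair the second term with a function $k\ge0$ supported in $\frac14B$. Split into regions $r\le d(y,z)<2r$, with $r$ dyadic. For each $r$, cover $\frac14B$ by balls $Q$ of radius $r/8$ with bounded overlap. For the relevant $z$, the function $K(\cdot,z)$ is harmonic and at most $Cr^{2-n}$ on $2Q$. Thus (3) gives $[|\nabla K(\cdot,z)|^q]_Q^{1/q}\le Cr^{1-n}$. Also $D(G(y),G(z))\le\ell_{24Q}(y)+\ell_{24Q}(z)$.

Take $p=1+\frac1{2n}$. By Hölder's inequality and (8), the contribution of $Q$ is at most
$$Cr^{1-n}|Q|^2[k^p]_Q^{1/p}[b^p]_{24Q}^{1/p}.$$
Write $\mathcal M_pk=(\mathcal Mk^p)^{1/p}$, where $\mathcal M$ is the maximal operator. The sum of the contributions is at most
$$C\iint d(y,z)^{1-n}\mathcal M_pk(y)\,\mathcal M_pb(z)\le C\|k\|_{n/(n-1)}\|b\|_{n/2}.$$
This proves (9).

**Step 4: decay.** For $0<t\le1/2$, put
$$A(t)=\sup_{y\in B(o,4)}a\big(B(y,t(4-d(o,y)))\big).$$
Each ball in this family is covered by boundedly many balls $\frac14B'$, with $B'$ in the same family. Hence (9) gives $A(t)\le C\tau+CA(t)^2$. Since $A$ is continuous and $A(0^+)=0$, we obtain $A(1/2)\le C\tau$.

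The Poincaré inequality and (8) give $\operatorname{osc}B\le Ca(2B)$. For a small fixed $\theta$ and small $\tau$, (9) becomes
$$a(\theta B)\le\tfrac12a(2B)+C\|\mathrm{Ric}\|_{L^{n/2}(B)}.$$
Iteration gives $\alpha>0$ such that, uniformly in $y\in B(o,2)$,
$$\operatorname{osc}B(y,s)\le C\tau s^\alpha+o(1)\qquad(s\le1/2).\tag{10}$$

**Step 5: the limit.** By (6) and (10), letting first $i\to\infty$ and then $s\to0$ in $G_{B(y,s)}$ produces a positive definite Hölder function $G_\infty$. By (∗) and (10), the limit of the maps $u$ is a chart, and
$$d(y,z)=(1+o(1))\,|G_\infty(y)^{-1/2}(u(y)-u(z))|\quad\text{as }d(y,z)\to0.$$
Thus the limit distance is locally that of the Riemannian metric $G_\infty^{-1}$.

On $U$, (10) gives $G_i\to G_\infty$ in measure. By (8), $G_i^{\pm1}$ converges in $L^q$ for any prescribed $q=q(n)$. By (8) and Step 4, $\partial G_i$ is bounded in $L^{5/2}$, and $\sqrt{\det g_i}\,\Delta G_i$ is bounded in $L^{5/4}$.

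Test the latter expression against $\chi(G_i-G_\infty)$, with $\chi$ a cutoff, and integrate by parts. This gives $\int\chi|\nabla(G_i-G_\infty)|_{g_i}^2\,d\operatorname{vol}_i\to0$. So $\partial G_i$ converges locally in measure, and hence in $L^s_{\rm loc}$ for $s<5/2$. The Christoffel symbols converge in $L^2_{\rm loc}$, and the curvature tensors converge as distributions.

The limit is therefore a continuous $W^{1,2}$ solution of the Einstein equation in harmonic coordinates. This is a diagonal elliptic system with quadratic gradient growth, so the limit is smooth [Gia, Ch. VI]. Convergence of the curvature tensors also gives the assertion about flatness. ∎

## 5. Singularities

From now on we work in one of two cases.

- **Case I:** $n\ge3$ and $E=|\mathrm{Rm}|^{n/2}$.
- **Case II:** $n=4$, $M$ is oriented, and $E=|\mathrm{Ric}|^2$.

In this section and the next, "$\varepsilon$-small" also requires $\int E\le\varepsilon$ on the ball, and "admissible" is understood accordingly.

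**Proposition 3.** *In Case I, every admissible sequence has $\mathfrak r(o_i)\to\infty$.*

*Proof.* Otherwise, point picking and rescaling give an admissible sequence with $\mathfrak r(o)=1$ and $\mathfrak r\ge1/2$ on $B(o,R)$. By Proposition 2, the limit is a complete flat manifold. It has Euclidean volume growth, so it is $\mathbb R^n$. This contradicts $\nu(o,1)=1-\delta$. ∎

Call an admissible sequence *clean* if, after lowering $R_i$,
$$\nu(y,s)\ge1-\delta/2\ \Longrightarrow\ \mathfrak r(y)\ge s\qquad(y\in B(o,R),\ s\le R).$$

**Proposition 4.** *In Case II, every admissible sequence is clean. A limit containing a line has density $1$ everywhere. Every tangent cone of a limit is $\mathbb R^4/\Gamma$, where $\Gamma$ acts freely on $S^3$.*

*Proof.* We first treat clean sequences. Call a point of the limit *good* if its density exceeds $1-\delta/2$. Near a good point, cleanness bounds $\mathfrak r$ from below, so Proposition 2 applies. The good points thus form a smooth Ricci-flat manifold. It is orientable, because positively oriented charts and their transition maps converge uniformly.

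**Step 1: a clean limit $X=\mathbb R^2\times Y$ is $\mathbb R^4$.** If all points are good, then $X$ is flat with Euclidean volume growth, and we are done. Suppose that $x$ is not good, and take $o_i\to x$. Approximate the projection by harmonic maps $u:B(o,10)\to\mathbb R^2$.

*Stopping scales.* For $\omega=du^1$ or $du^1\wedge du^2$, the Bochner and Kato inequalities give $\Delta|\omega|\ge-Q$, where
$$Q=C|\nabla^2u|^2+C|\mathrm{Ric}|(1+|\nabla u|^2).$$
Thus $\Delta|\omega|$ is a measure. By (3) and (4),
$$\int\chi\,\big|\Delta|\omega|\big|\le\int|\nabla\chi||\nabla\omega|+2\int\chi Q\longrightarrow0.$$
Also $F=|\mathrm{Ric}||\nabla u|\to0$ in $L^{4/3}(B(o,5))$. Choose $\kappa_i\to0$ so slowly that
$$\mathfrak n=\kappa^{-1}(|\Delta J_1|+|\Delta J_2|)+F^{4/3}\operatorname{vol}$$
has mass tending to zero on $B(o,5)$.

For $y\in B(o,1)$, let $s(y)$ be the largest $s\in(0,1]$ whose closed ball $B$ about $y$ satisfies
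$$\mathfrak n(B)\ge s^2\min(1,[J_1]_B,[J_2]_B).$$
Put $s(y)=0$ if there is none. Then $\sup s(y)\to0$. For $s(y)<r\le1$ and $B=B(y,r)$,
$$|\Delta J_\ell|(B)\le\kappa r^2[J_\ell]_B,\qquad \int_BF\le Cr^{5/2}.\tag{11}$$
The first inequality is invariant under rescaling and under lower triangular changes of $u$. For any fixed small $\tau$ and large $i$, it follows that
$$\operatorname{osc}B(y,r)\le\tau\qquad(r>0,\ s(y)\le r\le1).\tag{12}$$
Indeed, otherwise rescaling at the largest radius with oscillation $\tau$ contradicts Lemma 1(b).

*Choice of a fibre.* Let $B$ be the closed ball of radius $s=s(y)>0$. We have $-\Delta|\nabla u|\le F$. The Green bound and (11), summed over dyadic annuli, give
$$[|\nabla u|]_B\le C+C\int_{B(o,5)}\frac{F(z)}{(s+d(y,z))^2}\,dz\le C.$$
Put $L=T_B^{-1}$. By (12), we get $|L|\le C$, $L_{11}\le2[J_1]_B$ and $\det L\le2[J_2]_B$. Moreover, $T_Bu(5B)$ has diameter at most $Cs$. Hence
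$$|u(5B)|\le Cs^2\det L\le C\mathfrak n(B).$$
Vitali's lemma gives $|u(\{s>0\})|\to0$.

By (5), $|u(B(o,r))|$ is bounded below for each fixed $r>0$. So there are points $p_i\to x$ such that $s$ vanishes on the whole fibre
$$\Sigma_i=B(o,1)\cap u^{-1}(u(p_i)).$$

*Blow-up on the fibre.* Put $e(y)=\sup\{r\le1:\nu(y,r)\ge1-\delta/4\}$. Since $x$ is not good, $e(p_i)\to0$. Cleanness and inclusion of balls give $\mathfrak r\ge e(y)$ on $B(y,ce(y))$.

Apply point picking to $e$ on $\Sigma_i$, with $A_i\to\infty$ and $A_ie(p_i)\to0$. Rescale at the selected point $y_i$ so that $e(y_i)$ becomes $1$. By (11), (12) and Lemma 1(b), the normalized maps converge to the projection of a clean limit $\mathbb R^2\times Y'$.

The fibres converge to a nonempty closed set $\Sigma\subset\{0\}\times Y'$. Proposition 2 applies near each point of $\Sigma$. In its charts, the normalized maps converge uniformly to a submersion. By Brouwer degree, every nearby zero of this submersion is a limit of zeros. Thus $\Sigma$ is also open, and $\Sigma=\{0\}\times Y'$.

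All points of $\mathbb R^2\times Y'$ are therefore good, so this space is $\mathbb R^4$. This contradicts $\nu(y_i,1)=1-\delta/4$.

**Step 2: cones.** Suppose a clean limit is $\mathbb R\times C(Y)$. Off the axis, its tangent cones split $\mathbb R^2$, so it is smooth there by Step 1. Then $Y$ is a closed orientable surface of curvature $1$, so $Y=S^2$. Applying this to tangent cones shows that any clean limit containing a line has density $1$ everywhere.

It follows that a clean limit which is a cone is smooth off its vertex. Its cross-section is an Einstein 3-manifold of curvature $1$, hence is $S^3/\Gamma$.

**Step 3: cleanness.** Put $t(y)=\inf\{s>\mathfrak r(y):\nu(y,s)\ge1-\delta/2\}$. If a sequence is not clean, point picking and rescaling give $t(o)=1$ and $t\ge1/2$ on $B(o,R)$. Then $\nu(o,1)=1-\delta/2$, and $\nu(o,s)\le1-\delta/2$ for $\mathfrak r(o)\le s\le1$.

Volume ratios in the limit are nonincreasing. Hence $\mathfrak r(o)\to0$, and the limit has density exactly $1-\delta/2$ at $o$. Since $t\ge1/2$, a tangent cone there is a limit of a clean sequence. By Step 2 its density is $1/|\Gamma|$, which cannot equal $1-\delta/2$. ∎

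**Lemma 5.** *In Case II there are $c_0,N>0$ with the following property. Suppose that $B(o,1/c_0)$ is $c_0$-small, and that $S\subset B(o,1)$ satisfies $\mathfrak r(x)\le c_0d(x,y)$ for all distinct $x,y\in S$. Then $\#S\le N$.*

*Proof.* Let $\mathcal D=\{1,\frac12,\frac13,\dots\}$, and fix $y\in S$. For small $\zeta$ and $c_0$, the following holds: if $\nu(y,\cdot)$ stays within $\zeta$ of $\mathcal D$ on $[\zeta s,s/\zeta]$, then no $x\in S$ has $s\le d(x,y)\le2s$. Indeed, counterexamples with $\zeta,c_0\to0$ would converge to a cone, by (R4). This cone is smooth off its vertex, so cleanness would bound $\mathfrak r(x)/s$ from below.

Next let $I$ be a nondegenerate compact interval disjoint from $\mathcal D$. For small $c_0$, the function $\nu(y,\cdot)$ can remain in $I$ only over a bounded range of $\log s$. Otherwise some limit would have a density in $I$. It follows that $\nu(y,\cdot)$ cannot cross $I$ upwards as $s$ increases, since such a crossing would survive in a limit and violate monotonicity.

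Apply the no-crossing statement to short intervals on both sides of $I$. Between two visits to $I$, the function must stay in a slightly larger interval disjoint from $\mathcal D$. Thus all visits to $I$ lie in a bounded range of $\log s$.

Finitely many such intervals cover the possible values of $\nu$ at distance at least $\zeta$ from $\mathcal D$. Therefore the distances from $y$ to the other points of $S$ occupy at most $K=K(v)$ dyadic intervals.

Split $S$ into at most $C$ sets of diameter less than $\operatorname{diam}(S)/8$. Within its own piece, each point sees at least one fewer dyadic interval. Induction gives $\#S\le C^K$. ∎

## 6. The flux estimate

Let $M$ be $v$-noncollapsed. An *$\eta$-gauge with $m$ sources* $x_1,\dots,x_m$ is a function
$$\rho=\min_{j\le m}\big(d(\cdot,x_j)+s_j\big),\qquad s_j>0,$$
such that $\rho\le5$ and $\int_{B(y,\rho(y)/5)}E\le\eta$ for every $y$. Adding sources preserves this property.

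Put $\hat g=\rho^{-2}g$ and $t=\log\rho$. Hats refer to $\hat g$. The function $t$ is 1-Lipschitz for $\hat g$, with $|\hat\nabla t|=1$ almost everywhere. For small $\eta$, (T) makes $\hat g$ uniformly Ahlfors regular at small scales. In particular, a $\hat g$-ball of radius $L$ is covered by $C(L)$ unit balls.

A *cylinder* is a space $\mathbb R\times Y$, with height function $t$, where $Y=S^{n-1}/\Gamma$ is a smooth space form and $|\Gamma|\le C(n,v)$. There are finitely many cylinders.

Call $y$ a *$\beta$-neck point* if $\hat B(y,1/\beta)$ contains no source and is $\beta$-close to a ball in a cylinder. Closeness is in the measured Gromov–Hausdorff sense and includes the function $t-t(y)$. Let $\mathcal B$ be the set of all other points.

**Proposition 6.** *For every small $\beta$ there are $\eta,C>0$, depending on $n,v,\beta$, such that for every $\eta$-gauge with $m$ sources, $\mathcal B$ is covered by $Cm$ unit $\hat g$-balls.*

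The proof studies the flux
$$\mathcal F(\phi)=\int\hat g(\hat\nabla t,\hat\nabla\phi)\,d\widehat{\operatorname{vol}}=\int\rho^{1-n}\langle\nabla\rho,\nabla\phi\rangle\,d\operatorname{vol}.$$

### Limits far from the sources

Let $\eta_i\to0$, and let the $\hat g$-distance from $y_i$ to the sources tend to infinity. Rescale so that $\rho(y_i)=1$, and take a pointed measured limit $Z$ for the metrics $\hat g$. The functions $\rho$ converge, and the $g$-distances converge locally.

Let $S\subset Z$ consist of the limits of points with $\mathfrak r/\rho\to0$. It is empty in Case I, and discrete in Case II by Lemma 5. On $Z\setminus S$, Proposition 2 applies, and the limit $g$ is flat in Case I and Ricci-flat in Case II.

No point of $S$ is interior to a minimizing $g$-geodesic. A tangent cone there would contain a line, so Proposition 4 would bound $\mathfrak r$ from below nearby.

Every $z\in Z$ is the endpoint of a unit-speed minimizing $g$-geodesic $\gamma:(0,\rho(z)]\to Z$ with $\rho(\gamma(s))=s$. It is obtained as a limit of geodesics from the minimizing sources. For $z\notin S$, the functions $s+d(\gamma(s),\cdot)$ are upper barriers for $\rho$ at $z$. Laplacian comparison along $\gamma$, with $s\to0$, gives $\Delta\rho\le(n-1)/\rho$. Thus
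$$\mu=-\operatorname{div}(\rho^{1-n}\nabla\rho)$$
is a nonnegative measure. This holds across $S$, since the vector field is locally bounded and small balls have volume $O(r^n)$.

If uniformly Lipschitz functions $\phi_i$, with uniformly bounded supports, converge to $\phi$, then
$$\mathcal F(\phi_i)\longrightarrow\int\phi\,d\mu.\tag{13}$$
Indeed, in the charts of Proposition 2, $d\rho_i$ and $d\phi_i$ converge weakly. The identities $|\nabla\rho_i|=1=|\nabla\rho|$ make the first convergence strong. Small neighbourhoods of $S$ contribute arbitrarily little.

**Lemma 7.** *If $\mu=0$, then $(Z,\hat g,t)$ is a cylinder.*

*Proof.* Off $S$, the function $\rho^{2-n}$ is harmonic. Hence $\hat\nabla t$ is a smooth unit vector field preserving $\widehat{\operatorname{vol}}$. The points whose trajectories reach a given point of $S$ within time $T$ form a set of volume at most $C(T/r)r^n$, for every small $r$. So almost every trajectory is complete.

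Taking limits, every point of $Z$ lies in the interior of a unit-speed curve along which $t$ increases at unit rate. Such a curve is a minimizing $g$-geodesic. Therefore $S=\emptyset$.

Bochner's formula now gives $\nabla^2\rho=(g-d\rho^2)/\rho$. Since $\hat g$ is complete, $g=d\rho^2+\rho^2g_Y$ on $(0,\infty)\times Y$. In both cases $Y$ has constant curvature $1$, so $Y=S^{n-1}/\Gamma$. Noncollapsing bounds $|\Gamma|$. ∎

### Necks

For the rest of this section, distances and volumes refer to $\hat g$.

A *section* of level $k\in\mathbb Z$ is a set $\{t=k\}\cap\hat B(y,10)$, with $t(y)=k$, at distance greater than $10$ from $\mathcal B$. Cross-sections of cylinders have diameter at most $\pi$. So, for small $\beta$, sections have diameter at most $4$, and distinct sections of the same level are far apart.

Join two sections if their levels differ by $1$ and their distance is at most $10$. Each section has at most one neighbour above and one below. The sections thus form disjoint maximal chains, each modelled on a single $Y$. For a chain with levels $a,\dots,a'$, its *neck* $U$ consists of the points with $a<t<a'$ within distance $2$ of the chain.

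Comparison with the cylinder gives the following properties.

- The necks are disjoint and avoid $\mathcal B$. Each is open and closed in its set $\{a<t<a'\}$.
- Every point farther than $30$ from $\mathcal B$ lies in a neck.
- The end sections of a chain are within distance $20$ of $\mathcal B$.
- At a point of $U$, put $l=\min(t-a,a'-t)$. Its distance from $M\setminus U$ is at least $l$, and its distance from $\mathcal B$ is at most $2l+30$.

Let $v_k$ be the volume of $U\cap\{k<t<k+1\}$.

### Proof of Proposition 6

We first prove three statements, each valid for sufficiently small $\eta$.

**(F1)** *There are $L,c,T_1$ such that, if $y\in\mathcal B$ is at distance at least $T_1$ from the sources, then*
$$\phi_y=\min\big(1,(L+1-\hat d(y,\cdot))_+\big)\quad\text{satisfies}\quad\mathcal F(\phi_y)\ge c.$$

Otherwise, for every $L$, some limit based at points of $\mathcal B$ has $\mu=0$ on the ball of radius $L$. By (13), a diagonal sequence has a limit with $\mu=0$ everywhere. Lemma 7 then contradicts the definition of $\mathcal B$.

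**(F2)** *For every $\zeta>0$ there is an integer $T$ such that every neck has $|v_k-\operatorname{vol}Y|\le\zeta$ for $a+T\le k<a'-T$.*

Counterexamples with $T\to\infty$ and $\eta\to0$ converge to a doubly infinite neck $Z$. There, $v_{k-1}-v_k$ is the $\mu$-integral of the tent function $(1-|t-k|)_+$. So $v_k$ is nonincreasing. It is bounded, and hence $\mu(Z)<\infty$.

Recentre at levels $k\to\pm\infty$. A diagonal argument and Lemma 7 show that the resulting limits are cylinders. They are close to $\mathbb R\times Y$, so for small $\beta$ they equal it. Both limits of $v_k$ are therefore $\operatorname{vol}Y$. Thus $v_k\equiv\operatorname{vol}Y$, a contradiction.

**(F3)** *For every $\zeta'>0$ there is $T'$ with the following property. If $0\le\phi\le1$ is 1-Lipschitz and supported in a unit ball at distance at least $T'$ from the sources, then $\mathcal F(\phi)\ge-\zeta'$.*

This follows from (13) and $\mu\ge0$.

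Let $b$ be the size of a maximal 1-separated subset of $\mathcal B$. There are at most $Cb$ necks. Take $T\ge L+2$ and $T'\ge T_1$. We split the constant function $1$ into three parts.

First, consider each neck with $a'-a>2T+3$. Let $\chi_U$ be the function of $t$ on $U$ that rises linearly from $0$ to $1$ on $[a+T,a+T+1]$ and falls to $0$ on $[a'-T-1,a'-T]$. Extend it by zero. By (F2),
$$\mathcal F(\chi_U)=v_{a+T}-v_{a'-T-1}\ge-2\zeta.$$

Second, choose a maximal $(2L+3)$-separated set among the points to which (F1) applies. It has at least $b/C(L)-C(T')m$ elements. The corresponding functions $\phi_y$ and the functions $\chi_U$ have disjoint supports.

Third, the remainder $1-\sum\chi_U-\sum\phi_y$ is nonnegative and 1-Lipschitz. It is supported within distance $2T+40$ of $\mathcal B$. A partition of unity divides it into at most $C(T)b$ uniformly Lipschitz pieces supported in unit balls. By (F3), all but $C(T')m$ of them have flux at least $-C\zeta'$. The others have flux at least $-C$.

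Adding the three parts gives
$$0=\mathcal F(1)\ge\Big(\frac c{C(L)}-C\zeta-C(T)\zeta'\Big)b-C(T')m.$$
Choose, in this order, $\zeta$, $T$, $\zeta'$, $T'$ and $\eta$, so that the coefficient of $b$ is positive. Then $b\le Cm$. ∎

## 7. Proof of Theorem A

### Smoothing

We use the standard centre-of-mass construction; see [Pe].

**Lemma 8.** *Let $(N_1,h_1)$ and $(N_2,h_2)$ be complete $n$-manifolds with $|\sec|\le\sigma$ and $\operatorname{inj}\ge1/2$. Let $\psi$ map the 1-neighbourhood of an open set $\Omega\subset N_1$ into $N_2$. Assume that $|d(\psi x,\psi y)-d(x,y)|\le\sigma$ whenever either distance is at most $1$. For small $\sigma$, there is a smooth embedding $\Phi:\Omega\to N_2$ within $\Psi(\sigma)$ of $\psi$, with $|\Phi^*h_2-h_1|\le\Psi(\sigma)$.*

*Proof.* Take a maximal $1/100$-separated subset of $\Omega$. On the ball of radius $1/10$ about each of its points, $\psi$ is $\Psi(\sigma)$-close to a map $\exp\circ O\circ\exp^{-1}$, with $O$ a linear isometry. By Jacobi field comparison, these maps are $\Psi(\sigma)$-close in $C^1$ on overlaps. Their centre of mass, weighted by a partition of unity with bounded gradients, is $C^1$-close to each of them. This gives the metric estimate and injectivity at distances below $1/100$. The hypothesis on $\psi$ gives injectivity at larger distances. ∎

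Call a manifold *$\sigma$-Reifenberg* if every ball of radius $r\le1$ is within pointed Gromov–Hausdorff distance $\sigma r$ of a Euclidean ball. The next lemma is a form of [CC, Appendix 1].

**Lemma 9.** *For small $\sigma$, a closed $\sigma$-Reifenberg manifold $M$ is diffeomorphic and $(1+C\sigma,C\sigma)$-quasi-isometric to a manifold $N$ with $|\sec|\le C\sigma$ and $\operatorname{inj}\ge1/2$. Here $C=C(n)$.*

*Proof.* For each $r=2^{-k}$, [FIKLN, Theorem 1] gives a manifold $N_k$ that is $(1+C\sigma,C\sigma r)$-quasi-isometric to $M$, with $|\sec|\le C\sigma r^{-2}$ and $\operatorname{inj}\ge r/2$. After rescaling, Lemma 8 shows that $N_k$ is diffeomorphic to $N_{k+1}$. For large $k$ it also applies to $N_k$ and $M$. Take $N=N_0$. ∎

### Choice of gauge

Fix a small $\sigma=\sigma(n)$. By Theorem B and (R4), we may fix $\delta$ so small that the following also holds. If $B(y,s/\delta)$ is $\delta$-small and $\mathfrak r(y)\ge s/\delta$, then $B(y,4s)$ is within distance $\sigma s/10$ of a Euclidean ball.

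We claim that, for every small $\eta$, there is an $\eta$-gauge with
$$m\le C(\eta)\Big(|M|+\int_ME\Big),\qquad \mathfrak r\ge c\rho,\tag{14}$$
where $c$ is independent of $\eta$.

Apply greedy selection to $e(y)=\sup\{r\le1:\int_{B(y,r)}E\le\eta\}$. Each selected ball has volume at least $v$ or energy $\eta$. This gives an $\eta$-gauge $\rho_1$ with $m_1\le|M|/v+\eta^{-1}\int E$ sources. In Case I, Proposition 3 now gives (14).

In Case II, fix a small $c_1$ and then a small $\beta_1$. At every $\beta_1$-neck point we have $\nu(y,c_1\rho_1(y))\ge1-\delta/2$, and hence $\mathfrak r(y)\ge c_1\rho_1(y)$ by cleanness. By Proposition 6, the set $W=\{\mathfrak r<c_1\rho_1\}$ is covered by $Cm_1$ balls to which Lemma 5 applies after rescaling.

Apply greedy selection to $\mathfrak r/c_0$ on $W$. By Lemma 5, at most $Cm_1$ points $x$ are selected. Adding them as sources, with $s=\mathfrak r(x)/c_0$, proves (14).

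### Shortening the necks

By (14), there is a large $A=A(n,v)$ for which $A^2\hat g$ is $\sigma$-Reifenberg. Here we use that $\rho$ varies by a factor $1+O(1/A)$ on unit balls of this metric. Increase $A$ so that all cylinders with metric $A^2(dt^2+g_Y)$ have $|\sec|\le\sigma$ and $\operatorname{inj}\ge1$. Next choose $\beta$ small in terms of $\sigma/A$, and then choose $\eta$ by Proposition 6.

Apply Lemma 9 to a sufficiently close smooth approximation of $A^2\hat g$. We obtain a manifold $(N,h_0)$ diffeomorphic to $M$.

Consider a neck with $a'-a>20$. Near each level $k$, it has a $\Psi(\beta)$-approximation $\psi_k$ from a piece of $\mathbb R\times Y$, almost preserving $t$. By compactness, consecutive approximations agree up to an isometry of $Y$ and an error $\Psi(\beta)$. Compose them successively with isometries of $Y$ to remove the first discrepancy. Use $\psi_k$ on $[k,k+1)\times Y$. The resulting map is locally a $\Psi(\beta)$-approximation, with an error independent of the length of the neck.

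Compose it with the quasi-isometry to $N$. Lemma 8 gives a smooth embedding
$$\Phi:(a+2,a'-2)\times Y\to N$$
for which $\Phi^*h_0$ is within a factor $1+\Psi(\sigma)$ of $A^2(dt^2+g_Y)$. Different necks have disjoint images. By Proposition 6 and the listed properties of necks, the complement of the sets $\Phi([a+4,a'-4]\times Y)$ is covered by $Cm$ unit balls.

In collars of the two ends, interpolate from $h_0$ to the product metric, making the metric exactly a product on $[a+3,a'-3]\times Y$. Then replace the interval $[a+4,a'-4]$ by an interval of length $1$. This does not change the diffeomorphism type.

The new manifold is covered by $Cm$ unit balls. Each of its unit balls is $(1+\Psi(\sigma))$-bi-Lipschitz to a domain in $N$ or in a cylinder. So it is $\Psi(\sigma)$-Reifenberg after a fixed rescaling. Apply Lemma 9 again and rescale. We obtain a metric $h$ on $M$ with $|\sec_h|\le1$, $\operatorname{inj}_h\ge1$ and $\operatorname{vol}(h)\le Cm$. Together with (14), this proves Theorem A in Cases I and II.

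Finally, let $M^4$ be nonorientable. Its oriented double cover is $v$-noncollapsed. Case II and the Gauss–Bonnet formula for $h$ give $|\chi(M)|\le C(|M|+\int|\mathrm{Ric}|^2)$. The same formula for $g$ gives
$$\int|\mathrm{Rm}|^2\le32\pi^2\chi(M)+4\int|\mathrm{Ric}|^2.$$
Case I now applies to $M$. ∎

## 8. Proofs of the corollaries

**Corollary C.** Noncollapsing and the volume bound give Gromov–Hausdorff precompactness. By the last paragraph, we may assume Case I. The gauges in (14) have boundedly many sources, so they subconverge to a function with finitely many zeros. Away from these zeros, (14) makes the limit locally Reifenberg flat. It is a topological manifold there by [CC, Appendix 1]. ∎

**Corollary D(a).** Take a Yamabe minimizer of unit volume. Its scalar curvature is $Y=Y[g]\le Y_0:=Y[S^4]$, and
$$Y\|w\|_4^2\le6\|\nabla w\|_2^2+Y\|w\|_2^2.\tag{15}$$
When $Y$ is bounded below by a positive constant, this inequality implies uniform noncollapsing [CQY1, §2]. Moreover,
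$$\int|\mathrm{Ric}|^2=\frac{Y^2}3-2\int\sigma_2,\qquad Y^2\ge24\int\sigma_2.$$
Theorem A gives both assertions. ∎

**Corollary D(b).** Take unit-volume Yamabe minimizers with $Y>0$ and $\int\sigma_2\to16\pi^2=Y_0^2/24$. It suffices to show that a subsequence consists of manifolds diffeomorphic to $S^4$. We have $Y\to Y_0$ and $\|\mathrm{Ric}-\frac14Y_0g\|_2\to0$.

Suppose that $\mathfrak r(y_i)\to0$, and rescale by $\mathfrak r(y_i)$. Theorem B gives a limit with asymptotic volume ratio $\theta\le1-\delta$. Test (15) with truncated Euclidean Sobolev extremals of large width, composed with the distance from $y_i$. Volume convergence gives $Y_0\le\theta^{1/2}Y_0$, a contradiction.

So $\mathfrak r$ is bounded below. By Proposition 2, a subsequence converges to a closed smooth manifold of unit volume with $\mathrm{Ric}=\frac14Y_0g$. By Bishop's theorem, this is the round sphere. Lemmas 8 and 9, applied at a small fixed scale, show that $M_i$ is diffeomorphic to $S^4$ for large $i$. ∎
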